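\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
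\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ue}{{\underline{\eta}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SM}{\mathrm{SM}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ssm}{ssm}
\DeclareMathOperator{\pr}{pr}

\title[Thom polynomials for multi-singularities]{Thom polynomials for multi-singularities,\\ absolute and relative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kazarian's conjecture predicts that the multi-singularity loci of a map are expressed by universal residual polynomials in its characteristic classes, through a sum over set partitions.
We prove the conjecture and two refinements.
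(1) The source and target formulas hold with integer coefficients for all proper maps, in every relative dimension. They follow from one identity on a fiber product, valid for algebraic maps over a perfect field, for holomorphic maps, and modulo $2$ for $C^\infty$ maps.
(2) If one of the prescribed types is singular, the formulas lift to cohomology relative to a non-singular part of the map, with no additional term.
(3) Segre--Schwartz--MacPherson classes of multi-singularity loci obey formulas of the same shape, as conjectured by Ohmoto and Koncki--Rim\'anyi.
The proofs rest on an excision argument in the Chow groups of a stack of finite algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A Thom polynomial expresses the locus where a map $f \colon M \to N$ has a given singularity type in terms of the classes $c(f) = c(f^*TN - TM)$.
Many counting problems, such as those of multiple points, multi-secant lines and nodal curves, involve several points at once.
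A {\it multi-singularity of type $\ue = (\eta_1, \dots, \eta_r)$} is a tuple of distinct points $x_1, \dots, x_r \in M$ with a common image such that $f$ has type $\eta_i$ at $x_i$.
Projecting the closure of the set of these tuples by $x_1$ and by $f(x_1)$, one obtains a source class $m_\ue(f)$ on $M$ and a target class $n_\ue(f)$ on $N$.

Put $\kappa = \dim N - \dim M$.
Let $\Pi_r$ be the set of partitions of $[r] = \{1, \dots, r\}$.
For a block $B$ of a partition, write $\ue_B = (\eta_i)_{i \in B}$, and let $B_1$ be the block containing $1$.
Kazarian~\cite{Kaz03} asserted that there are universal {\it residual polynomials} $R_\ue$ such that
\begin{equation}\label{eq:kazarian}
    n_\ue(f) = \sum_{\pi \in \Pi_r} \prod_{B \in \pi} f_* R_{\ue_B}(f), \qquad
    m_\ue(f) = \sum_{\pi \in \Pi_r} R_{\ue_{B_1}}(f) \prod_{B \ne B_1} f^* f_* R_{\ue_B}(f)
\end{equation}
for generic proper holomorphic maps.
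This includes the classical multiple-point formulas of Ronga, Herbert and Kleiman~\cite{Ron73,Her81,Kle81}.
Kazarian supported it by an argument in complex cobordism and by many computations.
Following~\cite{Ohm24}, we call the statement {\it Kazarian's conjecture}.

The strongest result so far is due to Ohmoto~\cite{Ohm24}.
Using operations in algebraic cobordism, he proved the target formula with rational coefficients for proper morphisms over an algebraically closed field of characteristic zero.
He proved the source formula for a class of admissible maps with $\kappa \ge 0$.
He left open the source formula for arbitrary maps and for $\kappa < 0$, and asked for a classifying stack of multi-singularities.
The target formula for multiple points of generic maps was also studied by B\'erczi--Szenes~\cite{BS21}.
For Segre--Schwartz--MacPherson (SSM) classes, analogous formulas were conjectured by Ohmoto~\cite[\S6.4]{Ohm16}.
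Koncki--Rim\'anyi proved their existence for Mather multi-singularities up to the degree given by Mather's bound, and stated the general case as \cite[Conjecture 5.1]{KR25}.

Our starting point is the work of Tanabe~\cite{Tan26} on Thom polynomials relative to a map prescribed around the boundary.
His structure theorem concerns mono-singularities.
For multi-singularities, building on Ekholm--Sz\H{u}cs~\cite{ESz03}, he treats multiple points of immersions.
He observes that little is known in the real $C^\infty$ category even in the absolute case, and asks for structure theorems in this wider context.
A relative formula requires control of the supports of all classes involved.
We show that \eqref{eq:kazarian} comes from an identity with supports which is local in the source.

\subsection{Main result}

We work simultaneously in the three categories of Table~\ref{table:categories}.
In each of them, a {\it type} is a closed contact-invariant subvariety of a jet space, defined over $\kk$ (Definition~\ref{def:type}).
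The whole jet space is a type, denoted by $*$.
It is the closure of $A_0$, so $*^r = (*, \dots, *)$ describes $r$-fold points.
All other types are called {\it singular}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\caption{The three categories}\label{table:categories}
\begin{tabular}{|c||c|c|c|c|}
\hline
category & field $\kk$ & manifolds & homology $A_*$ & classes $c_i$ \\ \hline
algebraic & perfect & smooth quasi-projective & Chow groups & Chern \\ \hline
complex analytic & $\C$ & complex & Borel--Moore, $\Z$ & Chern \\ \hline
real $C^\infty$ & $\R$ & $C^\infty$ & Borel--Moore, $\Z_2$ & Stiefel--Whitney \\ \hline
\end{tabular}
\end{table}

\subsubsection{Absolute formula}

Let $M^r_N = M \times_N \dots \times_N M$.
For every map $f$, we define a class $[\ue(f)] \in A_*(M^r_N)$.
If $f$ is generic, it is the fundamental class of the closure of the set $\ue^\circ(f)$ of multi-singularities of type $\ue$ (Proposition~\ref{prop:generic}).
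If $f$ is proper, we put $m_\ue(f) = (\pr_1)_*[\ue(f)]$ and $n_\ue(f) = f_* m_\ue(f)$.
For $\pi \in \Pi_r$, let $\Delta_\pi \colon M^\pi_N \to M^r_N$ be the partial diagonal, and let $\delta_\pi^! \colon A_*(M^\pi) \to A_*(M^\pi_N)$ be the Gysin map of the diagonal $N \to N^\pi$.

\begin{maintheorem}[see \S\ref{sec:residual}]\label{main:absolute}
For every tuple $\ue$ of types, there is a homogeneous polynomial $R_\ue \in \Z[c_1, c_2, \dots]$ of degree $(r-1)\kappa + \sum_i \codim \eta_i$ such that, for every map $f \colon M \to N$ of relative dimension $\kappa$,
\begin{equation}\label{eq:main}
    [\ue(f)] = \sum_{\pi \in \Pi_r} (\Delta_\pi)_* \, \delta_\pi^! \Big( \mathop{\boxtimes}_{B \in \pi} R_{\ue_B}(f) \Big)
\end{equation}
in $A_*(M^r_N)$.
If $f$ is proper, then both formulas in \eqref{eq:kazarian} hold.
\end{maintheorem}

The polynomial $R_\ue$ is given by a finite formula in multidegrees of explicit affine varieties; see \eqref{eq:explicit}.
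It is unchanged by extension of $\kk$.
Hence the real formula is obtained from the complex one by reducing modulo $2$ and replacing $c_i$ with $w_i$.
This extends the theorem of Borel--Haefliger~\cite{BH61} to multi-singularities.

\subsubsection{Relative formula}

If $\ue$ has a singular entry, we show that $R_\ue(f)$ has a canonical lift supported on the singular set $\Sigma(f)$.
Suppose that $f$ agrees with a non-singular map $\varphi$ around a closed set $M_0 \subset M$.
Then the lift gives a class $R_\ue(f | \varphi) \in H^*(M, M_0)$.
If all entries of $\ue$ are $*$, we let $R_\ue(f | \varphi)$ mean the absolute class $R_\ue(f)$.

\begin{maintheorem}[see \S\ref{subsec:consequences}]\label{main:relative}
Let $f \colon M \to N$ be a proper holomorphic or $C^\infty$ map and $N_0 \subset N$ a closed set.
Assume that $f$ agrees with a non-singular map $\varphi$ around $M_0 = f^{-1}(N_0)$, and that $\ue$ has a singular entry.
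Then the relative target and source classes are
\[
    n_\ue(f | \varphi) = \sum_{\pi} \prod_{B \in \pi} f_* R_{\ue_B}(f | \varphi), \qquad
    m_\ue(f | \varphi) = \sum_{\pi} R_{\ue_{B_1}}(f | \varphi) \prod_{B \ne B_1} f^* f_* R_{\ue_B}(f | \varphi)
\]
in $H^*(N, N_0)$ and $H^*(M, M_0)$, respectively.
\end{maintheorem}

Thus the multiple points of $\varphi$ cause no correction term.
The relative problem for $*^r$ is different, since linking invariants of $\varphi$ enter~\cite{ESz03,Tan26}, and we do not treat it.

\subsubsection{SSM classes}

Here we work with complex algebraic maps and allow constructible types.
Let $c_*$ be MacPherson's transformation~\cite{Mac74}.
For a constructible function $\psi$ on a manifold $Y$, put $\ssm(\psi) = c(TY)^{-1} c_*(\psi)$.
If $f$ is finite, let $n^\ex_\ue(y)$ be the number of orderings $(x_1, \dots, x_r)$ of the {\it entire} fiber $f^{-1}(y)$ which have type $\ue$.
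Let $m^\ex_\ue(x)$ be the number of such orderings of $f^{-1}f(x)$ with $x_1 = x$.
In the target we allow $\ue = \varnothing$, which gives the complement of the image.

\begin{maintheorem}[see \S\ref{sec:ssm}]\label{main:ssm}
For every tuple $\ue$ of constructible types, there is a series $R^\SM_\ue \in \Z[[c_1, c_2, \dots]]$ such that, for every locally stable $f$, the class $c(TN)^{-1} c_*(1_{\ue^\circ(f)})$ equals the right-hand side of \eqref{eq:main} with $R$ replaced by $R^\SM$.

If $\kappa \ge 1$, there are series $S_\ue \in \mathbb{Q}[[c_1, c_2, \dots]]$ such that, for every finite locally stable $f$,
\begin{align*}
    \ssm(n^\ex_\ue) &= \exp \big( f_* S_\varnothing(f) \big) \sum_{\pi} \prod_{B \in \pi} f_* S_{\ue_B}(f), \\
    \ssm(m^\ex_\ue) &= c(f) \exp \big( f^* f_* S_\varnothing(f) \big) \sum_{\pi} S_{\ue_{B_1}}(f) \prod_{B \ne B_1} f^* f_* S_{\ue_B}(f)
\end{align*}
with rational coefficients.
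For $\ue \ne \varnothing$, the series $S_\ue$ has integer coefficients.
\end{maintheorem}

This proves \cite[Conjecture 5.1]{KR25} for quasi-projective manifolds.
The exponential shape was derived there from the conjectured existence, and the integrality was observed there in computed examples.

\subsubsection{Method}

We define all classes on a quotient stack which classifies a finite algebra with $r$ marked points together with a section of a vector bundle on it.
Where the marked points are distinct, this stack is a product of classifying stacks of mono-singularities, so every class is a polynomial there.
We extend that polynomial to the whole stack and subtract it.
By excision, the remainder is supported where two points coincide, and we repeat the argument with $r-1$ points.
This gives a weak form of \eqref{eq:main}.
Its coefficients are then determined by testing on spaces of polynomial maps.

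Several ingredients have precedents.
The moduli stack of finite algebras and its relation to Hilbert schemes are described by Poonen~\cite{Poo08}.
Reduction to diagonals in Hilbert schemes, by a different inclusion--exclusion argument, is due to Li and Rennemo~\cite{Li06,Ren17}.
Compactified multi-jets of $C^\infty$ functions appear in Ancona--Letendre~\cite{AL25}.
The last step combines G\"ottsche's use of disjoint unions~\cite{Got98} with the idea of Rim\'anyi's restriction method~\cite{Rim01}.

\subsection*{Organization}

Section~\ref{sec:families} replaces maps by families of sections.
Section~\ref{sec:definition} introduces the stack and defines the multi-singularity classes.
The structure theorem is proved in \S\ref{sec:structure}.
From it we deduce Main Theorems~\ref{main:absolute} and~\ref{main:relative} in \S\ref{sec:residual}, and Main Theorem~\ref{main:ssm} in \S\ref{sec:ssm}.

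\subsection*{Conventions}

Manifolds have pure dimension and no boundary unless stated otherwise, and $m = \dim M$ and $n = \dim N$ are positive.
We write $e$ for the top Chern or Stiefel--Whitney class, and $\sigma^!$ for the refined Gysin map of a section $\sigma$ of a vector bundle.
We use the rules of~\cite[Chapter 6]{Ful98} freely.
Chow groups of quotient stacks are those of~\cite{EG98}; they satisfy excision and homotopy invariance.

For $\kk = \C$ or $\R$, there is a cycle map from the Chow groups of a variety to $A_*$ of its set of $\kk$-points~\cite[Chapter 19]{Ful98}, \cite{BH61}.
It commutes with proper push-forwards, smooth pull-backs, the classes $c_i$ and the maps $\sigma^!$.
(Blowing up the zero scheme reduces the last compatibility to that for Cartier divisors.)
Applying it to approximations of Borel constructions gives the equivariant cycle map.

\section{Singularity types and families}\label{sec:families}

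\subsection{Types}

Let $K \ge 1$ and $J_K = \kk[z_1, \dots, z_m]/\mm^{K+1}$, where $\mm = (z_1, \dots, z_m)$.
The jet space $J^K(m,n) = \mm J_K^n$ carries the action of the contact group
\[ \K = \Aut(J_K, \mm) \ltimes \GL_n(J_K). \]
This smooth group is a semidirect product of $G = \GL_m \times \GL_n$ and a split unipotent group.

\begin{definition}\label{def:type}
A {\it constructible type} of relative dimension $\kappa$ is a sequence of $\K$-invariant constructible sets $\eta \subset J^K(m, m+\kappa)$, one for each $m$, each being the preimage of the next under the suspension $g(z) \mapsto (g(z), z_{m+1})$.
It is a {\it type} if these sets are closed and of a fixed pure codimension $\codim \eta$.
They may be empty for small $m$.
\end{definition}

Suspension is transverse to the orbits and preserves the local algebra.
Hence every closed invariant subvariety of pure codimension in a single jet space generates a type.
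The jets of maximal rank form a dense orbit, so a singular type consists of jets of non-maximal rank.
For a tuple of types, we always take a common $K$.

\subsection{Families of sections}

\begin{definition}
A {\it family} $\xi = (P \to T, E, s)$ consists of a submersion of manifolds $P \to T$ with $m$-dimensional fibers, a vector bundle $E$ of rank $n$ on $P$, and a section $s$ of $E$.
In the complex analytic category, we only require $s$ to be $C^\infty$ and holomorphic on each fiber.
\end{definition}

We write $V$ for the vertical tangent bundle and $X \subset P$ for the zero locus of $s$.
Let $\Sigma \subset X$ be the set where $ds \colon V \to E$ has non-maximal rank.
For $I \subset [r]$, put
\[ D^I = \{ (x_1, \dots, x_r) \in X^r_T \mid x_i \in \Sigma \text{ for all } i \in I \}. \]
For $\pi \in \Pi_r$, let $I/\pi$ be the set of blocks meeting $I$.
Then $\Delta_\pi$ maps $D^{I/\pi} \subset X^\pi_T$ into $D^I$.

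\begin{lemma}\label{lem:presentation}
For every map $f \colon M \to N$, there is a family with the following properties.
\begin{itemize}
    \item The base $T$ is $N$, or an affine bundle over $N$ in the algebraic category.
    \item The space $P$ is an open neighborhood of $M \times_N T$ in $M \times T$.
    \item The section $s$ is transverse to zero and $X = M \times_N T$. On $X$, we have $E = f^*TN$ and $ds = df$.
\end{itemize}
\end{lemma}

\begin{proof}
In the two non-algebraic categories, consider the vector $z - y \in T_yN$ in each chart of $N$.
Patching by a partition of unity in $y$, we obtain $\lambda(z,y) \in T_yN$ near the diagonal, with $\lambda(y,y) = 0$ and $\partial_z \lambda(y,y) = \mathrm{id}$.
It is holomorphic in $z$ in the complex case.
Shrink its domain so that it has no other zeros, and put $s(x,y) = \lambda(f(x), y)$.

In the algebraic category, take an affine bundle $a \colon T \to N$ with $T$ affine~\cite{Jou73}.
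Let $\bar N$ be a projective closure of $N$ and $\mathcal{I}$ the ideal of the graph of $a$ in $\bar N \times T$.
Put $E_0 = \cO(j) \boxtimes a^*(TN(-j))$.
Then $\mathcal{I}/\mathcal{I}^2 \otimes E_0 = a^* \End(TN)$.
For large $j$, Serre's vanishing theorem lifts the identity to a section $\lambda$ of $\mathcal{I} \otimes E_0$.
Near the graph, the zero scheme of $\lambda$ is the graph itself.
Pull back $(E_0, \lambda)$ by $f \times \mathrm{id}$.
\end{proof}

We call the family just constructed a {\it presentation} of $f$.
In local coordinates, its section differs from $f(x) - y$ by an invertible matrix.
By homotopy invariance, we identify $A_*(X^r_T)$ with $A_*(M^r_N)$, and similarly for $D^I$.

\subsection{Localized characteristic classes}

Let $\Lambda = \CH^*(BG) = \Z[c_i(V), c_j(E)]$.
For $I \subset [r]$, let $\Gamma_i \subset \Hom(\kk^m, \kk^n)$ be the variety of maps of non-maximal rank if $i \in I$, and the whole space otherwise.
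Put
\[ \Lambda^I_r = \CH^{G^r}_*(\Gamma_1 \times \dots \times \Gamma_r). \]
We use the same notation with $[r]$ replaced by any finite set.
The next lemma is the usual Euler class argument (cf.~\cite{FR04}).

\begin{lemma}\label{lem:injective}
The push-forward $\Lambda^I_r \to \Lambda^\varnothing_r = \Lambda^{\otimes r}$ is injective.
\end{lemma}

\begin{proof}
We prove injectivity for every closed union $Y$ of $G^r$-orbits, by induction on the number of orbits.
Let $O \subset Y$ be an open orbit.
Its stabilizer is an extension of a product of general linear groups by a split unipotent group, so $\CH^*_{G^r}(O)$ is a polynomial ring over $\Z$.
Its normal bundle $\bigoplus_i \Hom(\ker_i, \operatorname{coker}_i)$ has non-zero Euler class.
If $u \in \CH^{G^r}_*(Y)$ maps to zero, the self-intersection formula therefore gives $u|_O = 0$.
By excision, $u$ comes from $Y - O$, and the induction hypothesis applies.
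\end{proof}

On $P^r_T$, let $V_i$ and $E_i$ be the pull-backs of $V$ and $E$ from the $i$-th factor.
The bundle of fiberwise $1$-jets of sections of $E$ at $x_i$ contains $\Hom(V_i, E_i)$ as the jets with value zero.
An element $u \in \Lambda^I_r$ defines a class on the associated bundle with fiber $\prod_i \Gamma_i$, which lies in the direct sum of these jet bundles.
Its Gysin pull-back by the section $(j^1s(x_i))_i$ is denoted by
\[ u[\xi] \in A_*(D^I). \]

\begin{lemma}\label{lem:basic}
\begin{enumerate}
    \item The image of $u[\xi]$ in $A_*(P^r_T)$ is $U \cdot \prod_i e(E_i)$, where $U \in \Lambda^{\otimes r}$ is the image of $u$.
    \item If $s$ is transverse to zero, then $(u_1 \boxtimes \dots \boxtimes u_r)[\xi] = \delta^! \big( \boxtimes_i \, (ds)^! u_i \big)$, where $(ds)^! u_i$ is formed on $X$ and $\delta \colon T \to T^r$ is the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
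The quotient of the $i$-th jet bundle by $\Hom(V_i, E_i)$ is $E_i$, which gives (1).
For (2), the submanifold $P^r_T \subset P^r$ is the transverse preimage of the diagonal.
Since Gysin maps commute, the left-hand side equals $\delta^!(\boxtimes_i \, u_i[\xi])$.
Finally, $u_i[\xi]$ is computed by first cutting $P$ by $s = 0$, which gives $X$, and then pulling back by $ds$.
\end{proof}

\section{Definition of multi-singularity classes}\label{sec:definition}

\subsection{The classifying stack}

Fix $r, d \ge 1$.
Let $F$ be the variety, with its reduced structure, whose points consist of
\begin{itemize}
    \item a commutative unital algebra structure $A$ on $\kk^d$;
    \item algebra homomorphisms $x_1, \dots, x_r \colon A \to \kk$, not necessarily distinct, whose kernels satisfy $(\mm_1 \cdots \mm_r)^d = 0$ and $\dim \mm_i/\mm_i^2 \le m$;
    \item an $A$-module structure $W$ on $\kk^{nd}$ which is projective of rank $n$.
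\end{itemize}
These conditions are locally closed in an affine space.
The scheme $Z = \Spec A$ is supported exactly at the marked points $x_i$.
The group $G_d = \GL_d \times \GL_{nd}$ acts by change of bases, and we put
\[ \cF = \cF_{r,d} = [F/G_d]. \]
Let $\cH = \cH_{r,d} \to \cF$ be the vector bundle with fiber $W$.
A point of $\cH$ is a pointed finite scheme together with a section $w$ of a rank $n$ bundle on it.

For $I \subset [r]$, let $\cH^I \subset \cH$ be the reduced substack where $w(x_i) = 0$ for all $i \in [r]$ and where
\[ \dim \ker (dw \colon T_{x_i}Z \to W/\mm_i W) > \max(0, m-n) \quad \text{for all } i \in I. \]
It is closed, since this kernel is the tangent space of the zero scheme of $w$.

For a family $\xi$, let $\cF(\xi)$ be the space of pairs $(x, Z)$, where $x \in P^r_T$ and $Z$ is a subscheme of length $d$ of the fiber containing $x$, with support $\{x_1, \dots, x_r\}$.
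In the algebraic category we give it the reduced structure.
In the other categories, a subscheme means a collection of ideals of finite codimension in the rings of formal power series at the points.
There are maps
\[ q \colon \cF(\xi) \to P^r_T, \qquad \chi \colon \cF(\xi) \to \cF, \]
where $\chi(x, Z) = (\cO_Z, x, H^0(Z, E))$.
For a $G_d$-variety $S$ over $F$ and $\cS = [S/G_d]$, put $\cS(\xi) = \cS \times_\cF \cF(\xi)$, taking $\kk$-points in the non-algebraic categories.
Restricting $s$ to $Z$ gives a section $\sigma$ of the vector bundle $\cH(\xi) \to \cF(\xi)$.
Let $\xi_\aff$ be the family $\mathbb{A}^m \to \Spec \kk$ with the trivial bundle and the zero section.

\begin{lemma}\label{lem:smooth}
In the algebraic category, $q$ is proper and $\chi$ is smooth.
In the other categories, $\cF(\xi)$ is locally over $P^r_T$ an open subset of $T \times \cF(\xi_\aff)(\kk)$, compatibly with $q$ and $\chi$, and $\sigma$ is continuous.
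\end{lemma}

\begin{proof}
The scheme $Z$ lies in the subscheme defined by the $d$-th power of the product of the ideals of the $x_i$.
That subscheme is finite over $P^r_T$, so $q$ is projective.

For smoothness, first drop all conditions on the $\mm_i$ and do not pass to reduced structures.
Suppose that $(A, x, W)$ is extended over a square-zero extension of an affine base.
The map from the base to $T$ extends because $T$ is smooth.
The embedding $Z \to P$ extends over $T$ because $P \to T$ is smooth and $Z$ is affine, and it remains a fiberwise closed embedding.
The isomorphism $W \cong H^0(Z, E)$ extends because $W$ is projective.
Hence the classifying map is smooth, and $\chi$ is its base change to $\cF$.

In the other categories, take product charts around the distinct points among the $x_i$, place them in disjoint open subsets of $\kk^m$, and trivialize $E$.
This gives the local description.
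The continuity of the changes of charts and of $\sigma$ follows once we show that $h(t, \cdot)|_Z$ is continuous in $(t, x, Z)$ for every $C^\infty$ function $h(t,z)$, holomorphic in $z$ in the complex case.
Treating each chart separately, we may assume that $Z$ lies in one box or polydisc.
The polynomials $p_a(z_a) = \prod_i (z_a - x_{i,a})^d$, $1 \le a \le m$, vanish on $Z$.
Divide $h$ successively by $p_1, \dots, p_m$.
The remainder is a polynomial of bounded degree.
Its coefficients are polynomials in $x$ and in iterated divided differences of $h$, so they are continuous.
\end{proof}

Consequently, we have a pull-back
\[ \chi^* \colon \CH_*(\cS) \to A_*(\cS(\xi)). \]
In the non-algebraic categories it is defined as follows.
The principal $G_d(\kk)$-bundle of bases over $\cS(\xi)$ maps equivariantly to $S(\kk)$.
By the lemma, this map is locally a projection with manifold fibers, which are complex when $\kk = \C$.
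We compose the equivariant cycle map with the pull-back by this map.
In all categories, $\chi^*$ preserves fundamental classes and commutes with proper push-forwards, smooth pull-backs, Chern classes and Gysin maps of sections.

Let $V_Z$ be the vector bundle on $\cF(\xi)$ with fiber $H^0(Z, V)$.
For $\alpha \in \CH_*(\cH^I)$ and an integer polynomial $p$ in Chern classes, put
\[ \Phi_\xi(\alpha, p) = q_* \big( p(V_Z) \cap \sigma^! \chi^* \alpha \big) \in A_*(D^I), \qquad \Phi_\xi(\alpha) = \Phi_\xi(\alpha, 1). \]
The factor $p$ is needed only for SSM classes.

\subsection{Compactified multi-jets}

Take $d = r \dim J_K$.
The algebra $J_K^r$, with its $r$ points and a free module, defines an orbit $\cQ^\circ \cong B\K^r$ in $\cF_{r,d}$.
Let $\cQ = \cQ_{r,K}$ be its reduced closure.
We write $\cH_\cQ$ and $\cH^I_\cQ$ for the restrictions to $\cQ$.

\begin{lemma}\label{lem:Q}
At every geometric point of $\cQ$, we have $A/\mm_i^{K+1} \cong J_K$ for all $i$.
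The open part of $\cQ$ where the $x_i$ are distinct is $\cQ^\circ$.
The map $q \colon \cQ(\xi) \to P^r_T$ is an isomorphism over tuples of distinct points, and $q_*[\cQ(\xi)] = [P^r_T]$.
\end{lemma}

\begin{proof}
The algebra $A/\mm_i^{K+1}$ is a quotient of $J_K$ because $\dim \mm_i/\mm_i^2 \le m$.
Its dimension is at least $\dim J_K$ by semicontinuity.
This proves the first assertion, and comparing lengths proves the second.
Over distinct points, $Z$ is thus the union of the $K$-th order neighborhoods of the $x_i$.
This part is dense in $\cQ(\xi_\aff)$, and in $\cQ(\xi)$ for any algebraic $\xi$, because $\chi$ is smooth.
Hence $q$ is proper and birational.
In the non-algebraic categories, an equality of classes of top dimension can be checked in the charts of Lemma~\ref{lem:smooth}.
\end{proof}

\begin{definition}\label{def:class}
Let $\ue$ be a tuple of types and $I$ the set of indices of its singular entries.
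Let $\cH(\ue) \subset \cH^I_\cQ$ be the closure of $\prod_i [\eta_i/\K] \subset \cH|_{\cQ^\circ}$.
The {\it multi-singularity class} is
\[ [\ue(\xi)] = \Phi_\xi([\cH(\ue)]) \in A_*(D^I). \]
If $\xi$ is a presentation of $f$, we denote this class, and its image in $A_*(M^r_N)$, by $[\ue(f)]$.
\end{definition}

It will follow from Theorem~\ref{thm:residual} and Lemma~\ref{lem:basic}(2) that $[\ue(f)]$ depends neither on $K$ nor on the presentation.

\subsection{Geometric meaning}

Let $\ue^\circ(\xi) \subset X^r_T$ be the set of tuples of distinct points such that the fiberwise jet of $s$ at $x_i$ lies in $\eta_i$ for all $i$.

\begin{definition}
Let $\xi$ be an algebraic family.
For a set $S$ of zeros of $s$ in a geometric fiber, let $Z_S$ be the subscheme of the fiber defined by the $d$-th power of the ideal of $S$.
We call $\xi$ {\it $(r,d)$-stable} if, whenever $\#S \le r$, the space $H^0(Z_S, E)$ is spanned by
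\begin{itemize}
    \item the derivatives of $s$ along lifts of tangent vectors of $T$;
    \item the derivatives of $s$ along $H^0(Z_S, V)$;
    \item the subspace $\End(E|_{Z_S}) \cdot s$.
\end{itemize}
\end{definition}

A map is {\it locally stable} if all its multi-germs at finite subsets of fibers are infinitesimally stable.
A presentation of such a map is $(r,d)$-stable for all $r$ and $d$, since the condition is then a truncation of Mather's equation $tf(\theta_M) + \omega f(\theta_N) = \theta(f)$.

\begin{example}[polynomial families]\label{ex:polynomial}
Let $V$ and $E$ be vector bundles of ranks $m$ and $n$ on a manifold $Y$.
Let $T$ be the total space of $\bigoplus_{j=0}^{D} \mathrm{Sym}^j V^\vee \otimes E$, let $P = T \times_Y V$, and let $s$ be the evaluation.
For $D \ge r(d+1)$, polynomials of degree at most $D$ realize arbitrary $d$-jets at any $r$ distinct points.
In particular, this family is $(r,d)$-stable.
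\end{example}

\begin{lemma}\label{lem:stable}
If $\xi$ is $(r,d)$-stable, then the morphism $\cF(\xi) \to \cH$ given by $\sigma$ is smooth at all points over $X^r_T$.
On $\CH_*(\cH^I)$, the map $\sigma^!\chi^*$ is the flat pull-back by this morphism.
For $d = r \dim J_K$, the class $[\ue(\xi)]$ is the fundamental class of the closure of $\ue^\circ(\xi)$.
\end{lemma}

\begin{proof}
The source and target are smooth over $\cF$, so smoothness can be checked on fibers.
The fiber of $\chi$ over $(A, x, W)$ parametrizes a point $t \in T$, an embedding $Z \to P_t$, and an isomorphism $H^0(Z,E) \cong W$.
Varying these three data changes $s|_Z$ by the three kinds of vectors in the definition of stability.
They span $H^0(Z,E)$ because $Z \subset Z_S$ for $S = \{x_1, \dots, x_r\}$.
The second assertion is \cite[Proposition 6.5]{Ful98}.
The last follows because smooth pull-back preserves reducedness and commutes with taking closures.
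\end{proof}

Stable maps need not be dense, so we also describe a weaker condition.
Let $d = r \dim J_K$ and $\pi \in \Pi_r$.
Define $\ue^\pi \subset J^d(m,n)^\pi$ as the set of multi-jets $(g_B)$ whose restriction to some subscheme $Z \subset \coprod_{B \in \pi} \Spec J_d$ lies in $\cH(\ue)$.
Here $x_i$ is the origin of the copy whose block contains $i$.
The possible $Z$ form a projective variety, so $\ue^\pi$ is a closed invariant subvariety.
We stratify it by its iterated singular loci.

\begin{definition}
A map $f$ is {\it generic with respect to $\ue$} if, for every $\pi$ and every stratum of $\ue^\pi$, its multi-jet extension on tuples of distinct points in $M^\pi$ is transverse to the manifold of multi-jets which have a common target and lie in that stratum.
\end{definition}

Locally stable maps are generic.
In the $C^\infty$ category, generic maps form a residual set by the multi-transversality theorem~\cite{Mat70}.

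\begin{proposition}\label{prop:generic}
If $f$ is generic with respect to $\ue$, then $[\ue(f)]$ is the fundamental class of the closure of $\ue^\circ(f)$.
\end{proposition}

\begin{proof}
For any family, the class $[\ue(\xi)]$ has dimension $\ell = \dim T - r\kappa - \sum_i \codim \eta_i$.
It is supported on the closed set $L = q(\sigma^{-1}\cH(\ue)(\xi))$.
If the coincidences of a tuple in $L$ are described by $\pi$, then its multi-jet lies in $\ue^\pi$.
For algebraic families, the converse holds at geometric points.

Apply this to the polynomial family over a point.
By Lemma~\ref{lem:stable}, $L$ is the closure of $\ue^\circ(\xi)$, so its part in the diagonals has dimension less than $\ell$.
The multi-jet map from tuples of distinct points of $X^\pi_T$ to $J^d(m,n)^\pi$ is smooth and surjective.
Hence
\[ \#\pi \cdot \kappa + \codim \ue^\pi > r\kappa + \sum_i \codim \eta_i \]
whenever $\#\pi < r$.

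Now take a presentation of a generic $f$.
Let $L^\circ \subset L$ be the open set of tuples of distinct points whose jets are smooth points of the $\eta_i$.
By transversality, $L^\circ$ is a manifold of dimension $\ell$, and our class restricts to its fundamental class.
By the above inequality, $L - L^\circ$ lies in a finite union of manifolds of smaller dimension.
Thus the class is determined by its restriction to $L^\circ$, which proves the assertion.
\end{proof}

\section{Structure of multi-singularity classes}\label{sec:structure}

\subsection{Structure theorem and its proof}

We fix $\kk$, $m$ and $n$.
An assignment $\xi \mapsto \Psi(\xi) \in A_*(D^I)$ is called {\it tautological} if there are elements $u_\pi \in \Lambda^{I/\pi}_\pi$ such that
\begin{equation}\label{eq:taut}
    \Psi(\xi) = \sum_{\pi \in \Pi_r} (\Delta_\pi)_* \, u_\pi[\xi]
\end{equation}
for all families $\xi$.
If $\kk = \C$ or $\R$, we require the same $u_\pi$ to work for algebraic families and for complex analytic or $C^\infty$ families, respectively.

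\begin{theorem}\label{thm:structure}
For all $r$, $d$, $I$, $p$ and $\alpha \in \CH_*(\cH^I_{r,d})$, the assignment $\Phi(\alpha, p)$ is tautological.
\end{theorem}

We argue by induction on $r$, assuming the theorem for $r-1$ and for all $d$, $I$, $p$, $\alpha$.
The proof consists of three claims.
For $r = 1$, the first claim is vacuous and no hypothesis is used.

\begin{claim}\label{claim:diagonal}
If $\alpha$ is pushed forward from the locus where two marked points coincide, then $\Phi(\alpha, p)$ is tautological.
\end{claim}

\begin{proof}
Such a class is a sum of classes pushed forward from the individual loci $\{x_i = x_j\}$.
The reduced substack $\{x_i = x_j\}$ of $\cF_{r,d}$ is $\cF_{r-1,d}$.
Over it, $\cH^I_{r,d}$ becomes $\cH^{I'}_{r-1,d}$, where $I'$ is the image of $I$ when $i$ and $j$ are identified.
The section $\sigma$ and the bundle $V_Z$ are unchanged.
So each summand gives the push-forward, by a partial diagonal, of an assignment which is tautological by the induction hypothesis.
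This is again of the form \eqref{eq:taut}.
\end{proof}

\begin{claim}\label{claim:excision}
For every $K$ and $\beta \in \CH_*(\cH^I_\cQ)$, where $\cQ = \cQ_{r,K}$, the assignment $\Phi(\beta)$ is tautological.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:Q} and the reducedness of $\cQ$, the spaces
\[ V_i = (\mm_i/\mm_i^2)^\vee, \qquad E_i = W/\mm_i W, \qquad W/\mm_i^2 W \]
form vector bundles on $\cQ$, and the last contains $\Hom(V_i, E_i)$.
On $\cH_\cQ$, the element $w$ gives a section of $\bigoplus_i W/\mm_i^2 W$.
The locus where it lies in the associated bundle with fiber $\prod_i \Gamma_i$ is exactly $\cH^I_\cQ$.
The Gysin map of this section therefore defines a homomorphism
\[ b \colon \Lambda^I_r \to \CH_*(\cH^I_\cQ). \]
On $\cQ(\xi)$, these bundles are the pull-backs by $q$ of the $1$-jet bundles on $P^r_T$, and $\sigma$ induces the section $(j^1s(x_i))_i$.
Since $q_*[\cQ(\xi)] = [P^r_T]$ and Gysin maps commute with proper push-forwards,
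\[ \Phi_\xi(b(u)) = u[\xi]. \]

The restriction of $\cH^I_\cQ$ to $\cQ^\circ$ is $\prod_i [\tilde\Gamma_i/\K]$, where $\tilde\Gamma_i \subset J^K(m,n)$ consists of the jets with linear part in $\Gamma_i$.
There, $b(u)$ is the flat pull-back of $u$ along
\[ \prod_i [\tilde\Gamma_i/\K] \to \prod_i [\Gamma_i/G]. \]
This pull-back is an isomorphism on Chow groups, because $\tilde\Gamma_i \to \Gamma_i$ is a $G$-equivariant vector bundle and the kernel of $\K \to G$ is split unipotent.
Hence we can choose $u$ so that $\beta - b(u)$ vanishes over $\cQ^\circ$.
By excision and Lemma~\ref{lem:Q}, this difference is pushed forward from the locus where two marked points coincide.
Claim~\ref{claim:diagonal} applies to it.
\end{proof}

\begin{claim}\label{claim:transfer}
Put $K = d$ and $\cQ = \cQ_{r,K}$.
For all $\alpha \in \CH_*(\cH^I_{r,d})$ and $p$, there is a class $\beta \in \CH_*(\cH^I_\cQ)$ such that $\Phi(\alpha, p) - \Phi(\beta)$ is tautological.
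\end{claim}

\begin{proof}
In this proof, $\cF$ and $\cH$ refer to length $d$.
We use the notation $Z'$ and $\sigma'$ for the objects belonging to $\cQ$.

By the definition of equivariant Chow groups, $\CH_*(\cH^I)$ is generated by classes $0^![\cS]$.
Here $\cE \to \cF$ is the vector bundle of a representation of $G_d$, the stack $\cS \subset \cE \times_\cF \cH^I$ is closed and integral, and $0$ is the zero section of $\cE$.
We may assume that $\alpha = 0^![\cS]$.
By Claim~\ref{claim:diagonal}, we may also assume that the open part $\cS^\circ$ with distinct marked points is dense in $\cS$.

Let $\cB \to \cQ$ be the reduced relative Hilbert scheme of subschemes $Z \subset Z'$ of length $d$ containing all the marked points.
It is projective over $\cQ$.
Forgetting $Z'$ gives a morphism $\cB \to \cF$, which need not be proper.
However, for every family, the corresponding map
\[ \mu \colon \cB(\xi) = \cB \times_\cQ \cQ(\xi) \to \cF(\xi) \]
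is proper, because both spaces are proper over $P^r_T$.
It is an isomorphism over tuples of distinct points.
Indeed, $Z'$ is then the union of the $d$-th order neighborhoods of the $x_i$, which contains every $Z$.

Let $\cS'$ be the closure of the reduced preimage of $\cS^\circ$ in $(\cE \times_\cF \cH^I) \times_\cF \cB$, and put
\[ \alpha' = 0^![\cS'] \in \CH_*(\cH^I \times_\cF \cB). \]
For algebraic $\xi$, Lemma~\ref{lem:smooth} shows that $\cS'(\xi)$ and $\cS(\xi)$ are reduced and that the parts with distinct points are dense in them.
So $\mu$ induces a proper birational map $\cS'(\xi) \to \cS(\xi)$, which preserves fundamental classes.
In the other categories, the same equality of fundamental classes follows by working in charts.
Applying $0^!$ and $\sigma^!$, we obtain
\begin{equation}\label{eq:transfer}
    \mu_* \sigma^! \chi^* \alpha' = \sigma^! \chi^* \alpha.
\end{equation}

Next, we show that $\mu^* V_Z$ is pulled back from $\cB$.
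Suppose that $Z'$ is embedded in a manifold of dimension $m$.
At each point $x$ of the support, the ideal of $Z'$ lies in $\mm_x^{d+1}$ by Lemma~\ref{lem:Q}, while the ideal of $Z$ contains $\mm_x^d$.
Hence the differentials of the equations of $Z'$ vanish on $Z$.
The surjection $V^\vee|_Z \to \Omega_{Z'} \otimes \cO_Z$ is therefore an isomorphism on every fiber, and so also over a reduced base.
Such embeddings exist locally on $\cB$ in the smooth topology, since $\cB(\xi_\aff) \to \cB$ is smooth and surjective.
Thus the spaces $\Hom(\Omega_{Z'}, \cO_Z)$ form a vector bundle $\mathcal{V}$ on $\cB$, whose pull-back to $\cB(\xi)$ is $\mu^* V_Z$.

Finally, restriction from $Z'$ to $Z$ is a surjection of vector bundles
\[ \rho \colon \cH_\cQ \times_\cQ \cB \to \cH \times_\cF \cB \]
which takes $\sigma'$ to $\sigma$.
The preimage of $\cH^I \times_\cF \cB$ lies in $\cH^I_\cQ \times_\cQ \cB$, because enlarging $Z$ can only enlarge $\ker dw$.
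Let $\beta$ be the push-forward to $\cH^I_\cQ$ of $p(\mathcal{V}) \cap \rho^* \alpha'$.
Since $\sigma'^! \rho^* = \sigma^!$, equation \eqref{eq:transfer} and the projection formula give $\Phi_\xi(\beta) = \Phi_\xi(\alpha, p)$.
\end{proof}

Claims~\ref{claim:excision} and~\ref{claim:transfer} complete the induction step.
All choices were made on stacks, independently of $\xi$ and of its category.
This proves Theorem~\ref{thm:structure}. \qed

\subsection{Relevance to Hilbert scheme classes}

\begin{remark}
The classes in~\cite{Ohm24} are defined by asking $f$ to be constant on finite subschemes with given local algebras $A_1, \dots, A_r$.
Such classes are covered as follows.
Let $\kk$ be algebraically closed, let $\Xi \subset \cF$ be the closure of the point $\prod_i A_i$, and let $\alpha$ be the class of the zero section of $\cH$ over $\Xi$.
For a presentation of $f$, the equation $s|_Z = 0$ says that $f$ is constant on $Z$, and $\Phi(\alpha)$ is the push-forward of its localized Euler class.
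The construction of Claim~\ref{claim:transfer} turns $\alpha$ into a multiple of an irreducible cycle.
Over $\cQ^\circ$, this cycle is the product of the push-forwards to $J^K(m,n)$ of the closures of
\[ \{ (Z, g) \mid Z \cong \Spec A_i, \ g|_Z = 0 \}. \]
Hence $\Phi(\alpha)$ equals $[\ue(f)]$, where $\eta_i$ is the image of the $i$-th variety, multiplied by the degrees of these $r$ projections.
\end{remark}

\section{Determining residual polynomials I: Fundamental classes}\label{sec:residual}

\subsection{Setup}

Let $Y$ be a product of two Grassmannians, with tautological bundles $V$ and $E$ of ranks $m$ and $n$.
In any given range of degrees, $\CH^*(Y) = \Lambda$ if the Grassmannians are large enough.
We always take them so, and treat identities in $\CH^*(Y)$ as identities in $\Lambda$.

Let $\xi_0 = (P_0 \to T_0, E, s)$ be the polynomial family over $Y$ with large $D$ (Example~\ref{ex:polynomial}).
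Define $\tau_\ue \in \Lambda$ as the class of the closure of $\ue^\circ(\xi_0)$ in $(P_0)^r_{T_0}$.
In other words, $\tau_\ue$ is the $G$-equivariant class, or multidegree, of the closure of
\[ \{ (x_1, \dots, x_r, g) \mid \text{the $x_i \in \mathbb{A}^m$ are distinct, $g(x_i) = 0$, and $g$ has type $\eta_i$ at $x_i$} \}, \]
where $g \colon \mathbb{A}^m \to \mathbb{A}^n$ ranges over polynomial maps of degree at most $D$.
Put $\varepsilon_j = e(V)^{j-1} e(E) \in \Lambda$.

\subsection{The residual formula}

\begin{theorem}\label{thm:residual}
For every tuple $\ue$ of types, there is a unique $R_\ue \in \Z[c_1, c_2, \dots]$ such that
\begin{equation}\label{eq:explicit}
    \varepsilon_r \cdot R_\ue(c(E-V)) = \sum_{\pi \in \Pi_r} (-1)^{\#\pi - 1} (\#\pi - 1)! \prod_{B \in \pi} \tau_{\ue_B}
\end{equation}
for all $m$.
If $\ue$ has a singular entry, then $R_\ue(c(E-V))$ is the image of a unique $\tilde R_\ue \in \Lambda^{\{1\}}_1$.
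Otherwise, put $\tilde R_\ue = R_\ue(c(E-V)) \in \Lambda^\varnothing_1$.
Then, for every family,
\begin{equation}\label{eq:family}
    [\ue(\xi)] = \sum_{\pi \in \Pi_r} (\Delta_\pi)_* \Big( \mathop{\boxtimes}_{B \in \pi} \tilde R_{\ue_B} \Big)[\xi] \quad \text{in } A_*(D^I).
\end{equation}
\end{theorem}

Fix $m$.
By Theorem~\ref{thm:structure}, we can choose an expression \eqref{eq:taut} for $[\ue(\xi)]$ and for the class of each subtuple.
Define $\tilde R_\ue$ to be the coefficient of the partition with one block, and let $R^m_\ue \in \Lambda$ be its image.
We prove two claims.

\begin{claim}\label{claim:product}
We have $u_\pi = \boxtimes_{B \in \pi} \tilde R_{\ue_B}$ for all $\pi$, and
\begin{equation}\label{eq:moment}
    \tau_\ue = \sum_{\pi \in \Pi_r} \prod_{B \in \pi} \varepsilon_{\#B} R^m_{\ue_B}.
\end{equation}
\end{claim}

\begin{proof}
Let $U_\pi \in \Lambda^{\otimes \pi}$ be the image of $u_\pi$.
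By Lemma~\ref{lem:injective}, the first assertion is equivalent to $U_\pi = \bigotimes_B R^m_{\ue_B}$.

For $\rho \in \Pi_r$, put $T = T_0^\rho$.
For each block $C \in \rho$, pull back $\xi_0$ by the $C$-th projection $T \to T_0$.
The disjoint union of these families over $T$ is again $(r,d)$-stable.
Consider the component of $P^r_T$ on which $x_i$ lies in the $C$-th copy for all $i \in C$.
It is the product $\prod_C (P_0)^C_{T_0}$, and $\ue^\circ$ restricts to the product of the loci $\ue_C^\circ(\xi_0)$.
The image of $\Delta_\pi$ meets this component only if $\pi$ refines $\rho$, which we write as $\pi \le \rho$.
In that case, let $C(B)$ be the block of $\rho$ containing $B \in \pi$.
The diagonal is then a vector subbundle over $T$ with quotient $\bigoplus_B V_{C(B)}^{\oplus(\#B-1)}$.
Pushing \eqref{eq:taut} forward and using Lemmas~\ref{lem:basic}(1) and~\ref{lem:stable}, we get
\begin{equation}\label{eq:test}
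    \prod_{C \in \rho} \tau_{\ue_C}(V_C, E_C) = \sum_{\pi \le \rho} U_\pi \big( (V_{C(B)}, E_{C(B)})_{B \in \pi} \big) \prod_{B \in \pi} \varepsilon_{\#B}(V_{C(B)}, E_{C(B)})
\end{equation}
in $\Lambda^{\otimes \rho}$.

We now use induction on $r$, and for fixed $r$ induction on $\rho$ with respect to refinement.
Suppose that $\rho$ has at least two blocks.
By \eqref{eq:moment} for each $\ue_C$, equation \eqref{eq:test} also holds with every $U_\pi$ replaced by $\bigotimes_B R^m_{\ue_B}$.
The terms with $\pi < \rho$ in the two equations agree by induction.
Hence so do the terms with $\pi = \rho$.
In these terms no variables are identified, and $\Lambda^{\otimes \rho}$ is a domain.
Therefore $U_\rho = \bigotimes_C R^m_{\ue_C}$.
If $\rho$ has one block, this equality is the definition, and \eqref{eq:test} becomes \eqref{eq:moment}.
\end{proof}

\begin{claim}\label{claim:quotient}
There is a unique $R_\ue \in \Z[c_1, c_2, \dots]$ such that $R^m_\ue = R_\ue(c(E-V))$ for all $m$.
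\end{claim}

\begin{proof}
Multiply $Y$ by a large projective space with tautological line bundle $L$.
Suspend $\xi_0$ by replacing $P_0$ with the total space of $L$ over it, $E$ with $E \oplus L$, and $s$ with $(s, \mathrm{id}_L)$.
The zero locus and the loci $\ue_B^\circ$ do not change.
The cokernel in the definition of stability does not change either.
So, for large $D$, Lemma~\ref{lem:stable} applies to the suspended family.
The class of the closure of $\ue^\circ$ in the new ambient space is $e(L)^r \tau_\ue$.
By \eqref{eq:family} in dimension $m+1$, which holds by Claim~\ref{claim:product}, this class also equals
\[ e(L)^r \sum_\pi \prod_{B \in \pi} \varepsilon_{\#B}(V,E) \, R^{m+1}_{\ue_B}(V \oplus L, E \oplus L). \]
Comparing with \eqref{eq:moment} and using induction on $r$, we obtain
\begin{equation}\label{eq:suspension}
    R^{m+1}_\ue(V \oplus L, E \oplus L) = R^m_\ue(V, E).
\end{equation}

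Consider the part of degree $j$, and let $m, n \ge j$.
In degrees at most $j$, the ring $\Lambda$ is freely generated by the classes $c_i(V)$ and $c_i = c_i(E-V)$ with $i \le j$.
So this part of $R^m_\ue$ is uniquely written as $Q(c(V), c)$ with integer coefficients.
Equation \eqref{eq:suspension} with trivial $L$ shows that $Q$ is independent of $m$.
Applying it to $j$ independent line bundles and then putting $c(V) = 1$, we find
\[ Q \Big( \prod_{i=1}^j c(L_i), \, c \Big) = Q(1, c). \]
The elementary symmetric polynomials are algebraically independent, so $Q$ does not depend on its first argument.
For small $m$, the assertion follows from \eqref{eq:suspension} with trivial $L$.
\end{proof}

M\"obius inversion on $\Pi_r$ turns \eqref{eq:moment} into \eqref{eq:explicit}.
This proves Theorem~\ref{thm:residual}. \qed

\subsection{Consequences}\label{subsec:consequences}

\begin{proof}[Proof of Main Theorem~\ref{main:absolute}]
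The class $\tau_\ue$ has degree $\sum_i (n + \codim \eta_i)$, so \eqref{eq:explicit} gives the degree of $R_\ue$.
Put $\tilde R_\ue(f) = (df)^! \tilde R_\ue$.
This class lies in $A_*(\Sigma(f))$ if $\ue$ has a singular entry, and its image in $A_*(M)$ is $R_\ue(f)$.
Applying \eqref{eq:family} and Lemma~\ref{lem:basic}(2) to a presentation of $f$, we get
\begin{equation}\label{eq:support}
    [\ue(f)] = \sum_{\pi \in \Pi_r} (\Delta_\pi)_* \, \delta_\pi^! \Big( \mathop{\boxtimes}_{B \in \pi} \tilde R_{\ue_B}(f) \Big) \quad \text{in } A_*(D^I).
\end{equation}
In the algebraic category, we have used that $T \to T^\pi \to N^\pi$ and $T \to N \to N^\pi$ are the same morphism.
Equation \eqref{eq:main} is the image of \eqref{eq:support} in $A_*(M^r_N)$.

If $f$ is proper, the compatibility of $\delta_\pi^!$ with push-forwards gives
\begin{equation}\label{eq:push}
    (\pr_1)_* (\Delta_\pi)_* \, \delta_\pi^! \Big( \mathop{\boxtimes}_{B \in \pi} a_B \Big) = a_{B_1} \prod_{B \ne B_1} f^* f_* a_B
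\end{equation}
for any classes $a_B$.
This proves the source formula.
The target formula follows by the projection formula.
\end{proof}

We turn to the relative version.
If $\ue$ has a singular entry, then $\tilde R_\ue(f) \in H^*(M, M - \Sigma(f))$ by Alexander duality.
We define $R_\ue(f | \varphi)$ as its restriction to $H^*(M, M_0)$.
This is the construction of \cite[\S3.1]{Tan26}, applied to $\tilde R_\ue$ in place of a refined fundamental class.
In particular, it is pulled back from a class in $H^*(BG, M_0)$ which depends only on $\varphi$.

\begin{proof}[Proof of Main Theorem~\ref{main:relative}]
The set $f(\Sigma(f))$ is closed and disjoint from $N_0$, so $f^{-1}f(\Sigma(f))$ is closed and disjoint from $M_0$.
Since $I \ne \varnothing$, the maps $f \circ \pr_1$ and $\pr_1$ send $D^I$ properly to these two sets.
The push-forwards of $[\ue(f)] \in A_*(D^I)$ therefore define the relative classes $n_\ue(f | \varphi)$ and $m_\ue(f | \varphi)$.
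For generic $f$, they are the Alexander duals of the target and source cycles by Proposition~\ref{prop:generic}.

Now push \eqref{eq:support} forward to the same two sets.
Formula \eqref{eq:push} holds with supports.
Each partition has a block meeting $I$, whose factor is supported on $\Sigma(f)$.
Restricting the resulting identities to $H^*(N, N_0)$ and $H^*(M, M_0)$ gives the assertion.
\end{proof}

For singular Seifert surfaces, only one term remains.

\begin{corollary}
Let $M$ be a compact $C^\infty$ manifold with boundary, and let $f \colon M \to \R^n$ agree with a non-singular map $\varphi$ around $\partial M$.
If all entries of $\ue$ are singular, then
\[ m_\ue(f | \varphi) = R_\ue(f | \varphi) \quad \text{in } H^*(M, \partial M; \Z_2). \]
\end{corollary}

\begin{proof}
Apply \eqref{eq:support} to the interior of $M$.
All factors are supported on the compact set $\Sigma(f)$, so \eqref{eq:push} is valid with supports there.
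A singular type has codimension at least $|\kappa| + 1$.
Hence $f_* \tilde R_{\ue_B}(f)$ has positive degree $\sum_{i \in B} (\kappa + \codim \eta_i)$, and it vanishes in $H^*(\R^n; \Z_2)$.
The first factor in each term is a relative class, so all terms with more than one block vanish.
\end{proof}

\begin{example}\label{ex:triple}
Let $m = 1$.
The closure of the $*^r$-locus in the polynomial family is cut out by divided differences, so
\[ \tau_{*^r} = \prod_{j=0}^{r-1} e(E \otimes V^{-j}). \]
Let $\kappa = 1$ and $v = c_1(V)$.
The first three factors are $c_2 + vc_1$, $c_2$, and $c_2 - vc_1 + 2v^2$.
Then \eqref{eq:explicit} gives $R_{*^2} = -c_1$ and $R_{*^3} = 2(c_1^2 + c_2)$, as in the classical double and triple point formulas.
\end{example}

\section{Determining residual polynomials II: SSM classes}\label{sec:ssm}

In this section, $\kk = \C$, all families are algebraic, and $\ue$ is a tuple of constructible types.
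Put $d = r \dim J_K$.
We use the following properties of $c_*$, with values in Chow groups.
\begin{itemize}
    \item It commutes with proper push-forwards, and $c_*(1_Y) = c(TY) \cap [Y]$ for smooth $Y$ \cite{Mac74}, \cite[Example 19.1.7]{Ful98}.
    \item It commutes with exterior products~\cite{Kwi92}.
    \item For a smooth morphism $a$, we have $c_*(a^*\psi) = c(T_a) \cap a^* c_*(\psi)$~\cite{Yok99}.
\end{itemize}

\subsection{Existence}

For an $(r,d)$-stable family, put
\[ \Psi_\ue(\xi) = c(TT)^{-1} \cap c_*(1_{\ue^\circ(\xi)}) \in \CH_*(X^r_T). \]

\begin{lemma}\label{lem:ssm}
On $(r,d)$-stable families, each homogeneous part of $\Psi_\ue$ agrees with a tautological assignment for $I = \varnothing$.
\end{lemma}

\begin{proof}
The set $\prod_i [\eta_i/\K]$ is constructible in $\cH^\varnothing$.
By equivariant resolution of singularities and induction on the dimension of the support, its characteristic function is a finite sum $\sum_j a_j (\rho_j)_* 1$.
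Here $a_j \in \Z$, the morphisms $\rho_j \colon \cY_j \to \cH^\varnothing$ are projective, and the $\cY_j$ are smooth quotient stacks.

By Lemma~\ref{lem:stable}, the variety $Y_j = \cY_j \times_\cH \cF(\xi)$ is smooth over $\cY_j$, hence smooth.
Push-forward of constructible functions commutes with base change.
So $1_{\ue^\circ(\xi)}$ is the sum of the push-forwards of $a_j 1_{Y_j}$ to $X^r_T$.

The description of the fibers of $\chi$ in Lemma~\ref{lem:stable} shows that its relative tangent bundle has class $TT + V_Z + \End_A(W)$ in $K$-theory.
Therefore
\[ TY_j = TT + V_Z + \nu_j, \qquad \nu_j = T\cY_j + \End_A(W) - W, \]
where $T\cY_j$ is the virtual tangent bundle of the quotient stack.
The class $\nu_j$ is defined on $\cY_j$ and is independent of $\xi$.
Writing $c$ for the total Chern class, we conclude that
\[ \Psi_\ue(\xi) = \sum_j a_j \, \Phi_\xi \big( (\rho_j)_* (c(\nu_j) \cap [\cY_j]), \, c \big). \]
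Theorem~\ref{thm:structure} applies in each degree.
\end{proof}

Let $\tau^\SM_\ue$ be the image of $\Psi_\ue(\xi_0)$ in the Chow ring of $(P_0)^r_{T_0}$, regarded as an element of the completion of $\Lambda$.

\begin{theorem}\label{thm:ssm}
There is a series $R^\SM_\ue \in \Z[[c_1, c_2, \dots]]$ satisfying \eqref{eq:explicit} with $\tau^\SM$ in place of $\tau$.
For every $(r,d)$-stable family, \eqref{eq:family} holds in $\CH_*(X^r_T)$ with $\Psi_\ue(\xi)$ and $R^\SM$ in place of $[\ue(\xi)]$ and $\tilde R$.
\end{theorem}

\begin{proof}
The proofs of Claims~\ref{claim:product} and~\ref{claim:quotient} involve only stable families, and use three properties of the classes.
They are tautological, they are multiplicative on products of loci over products of bases, and they depend only on $T$ and on the locus in $X^r_T$.
For $\Psi_\ue$, the first property is Lemma~\ref{lem:ssm}, the second is the product formula for $c_*$, and the third holds by definition.
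\end{proof}

By \eqref{eq:explicit}, the series $R^\SM_\ue$ is symmetric in the entries of $\ue$.
It has no terms of degree less than $(r-1)\kappa$, because $\ue_B^\circ(\xi_0)$ has codimension at least $n \cdot \#B$.

\subsection{Divisibility}

\begin{proposition}\label{prop:divisible}
Let $a$ be the order of a group of permutations of $[r]$ which fixes $1$ and preserves $\ue$.
Then $R^\SM_\ue$ is divisible by $a$.
\end{proposition}

\begin{proof}
Compactify the polynomial family by replacing $V$ with $\bar V = \mathbb{P}(V \oplus \cO)$ and $E$ with $E \otimes \cO(D)$.
The base $T_0$ is unchanged, and the family is $(r,d)$-stable for large $D$.
Let $T$ be the fiber product of $a$ copies of $T_0$ over $Y$.
Pull the compactified family back by each of the $a$ projections, and take the disjoint union.
The resulting family is $(r,d)$-stable, and its section is transverse to zero.
Its zero locus is $X = X_1 \sqcup \dots \sqcup X_a$, where each $X_i$ is a vector bundle over $\bar V$.
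The map $g \colon X \to T$ is proper, and $c(g)$ is the total Chern class of $E \otimes \cO(D)$ minus the vertical tangent bundle.
Theorem~\ref{thm:ssm}, Lemma~\ref{lem:basic}(2) and \eqref{eq:push} give
\[ c(TT)^{-1} \cap c_* \big( (\pr_1)_* 1_{\ue^\circ} \big) = \sum_\pi R^\SM_{\ue_{B_1}}(g) \prod_{B \ne B_1} g^* g_* R^\SM_{\ue_B}(g). \]

The group acts freely on the fibers of $\pr_1 \colon \ue^\circ \to X$.
Their Euler characteristics, and hence the left-hand side, are divisible by $a$.
Permuting the factors of $T$ permutes the $X_i$ and acts trivially on $\CH^*(T) = \CH^*(Y)$.
So every $g_* R^\SM_{\ue_B}(g)$ is a sum of $a$ equal classes.
It follows that the one-block term $R^\SM_\ue(g)$ is divisible by $a$.

Restrict this term to the part of $X_1$ over $V \subset \bar V$.
There $\cO(1)$ is trivial and the Chow ring is $\CH^*(Y)$.
Thus each homogeneous part of $R^\SM_\ue(c(E-V))$ is divisible by $a$ in $\Lambda$.
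In a fixed range of degrees and for large $m$, the classes $c_i(E-V)$ belong to a system of free generators of $\Lambda$.
This proves the assertion.
\end{proof}

\subsection{Loci with prescribed entire fiber}

\begin{proof}[Proof of Main Theorem~\ref{main:ssm}]
Apply Theorem~\ref{thm:ssm} to a presentation of $f$.
By the smooth pull-back formula for $c_*$, the class $\Psi_\ue(\xi)$ is the pull-back of $c(TN)^{-1} c_*(1_{\ue^\circ(f)})$.
The first assertion now follows from Lemma~\ref{lem:basic}(2).

Let $\kappa \ge 1$ and define
\[ S_\ue = \sum_{j \ge 0} \frac{(-1)^j}{j!} R^\SM_{(\ue, *^j)} \quad (\ue \ne \varnothing), \qquad
   S_\varnothing = \sum_{j \ge 1} \frac{(-1)^j}{j!} R^\SM_{*^j}. \]
The sums converge because the $j$-th term has no part of degree less than $(r+j-1)\kappa$.
If $\ue \ne \varnothing$, each term has integer coefficients, by Proposition~\ref{prop:divisible} applied to the permutations of the last $j$ entries.

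Let $f$ be finite and locally stable.
In a fiber with $\ell$ points, a tuple of type $\ue$ has $j!\binom{\ell-r}{j}$ extensions to a tuple of type $(\ue, *^j)$.
The sum $\sum_j (-1)^j \binom{\ell-r}{j}$ is $1$ if $\ell = r$ and $0$ if $\ell > r$.
Hence
\[ m^\ex_\ue = \sum_{j \ge 0} \frac{(-1)^j}{j!} (\pr_1)_* 1_{(\ue, *^j)^\circ(f)}, \qquad
   n^\ex_\ue = \sum_{j \ge 0} \frac{(-1)^j}{j!} (f \circ \pr_1)_* 1_{(\ue, *^j)^\circ(f)}, \]
where the term with $r = j = 0$ is $1_N$.
Apply $\ssm$, and substitute the first assertion together with \eqref{eq:push}.
In the source, the factor $c(f)$ appears because $c(TM)^{-1} = c(f) \, f^*c(TN)^{-1}$.

A partition of $[r+j]$ amounts to a partition of $[r]$, an assignment of some of the $j$ extra points to its blocks, and a partition of the remaining extra points.
Summing over the points assigned to a block $B$ replaces $R^\SM_{\ue_B}$ by $S_{\ue_B}$.
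By the exponential formula, the remaining points contribute $\exp(f_* S_\varnothing(f))$.
This gives both formulas.
\end{proof}

\begin{example}
Let $m = 1$ and $\kappa = 1$.
The closure of the $*^2$-locus in the polynomial family is smooth, and it meets the diagonal in a smooth divisor with normal bundle $V$.
Hence
\[ \tau^\SM_* = \frac{c(V) \, e(E)}{c(E)}, \qquad
   \tau^\SM_{*^2} = \frac{c(V) \, e(E) \, e(E \otimes V^{-1})}{c(E) \, c(E \otimes V^{-1})}. \]
By \eqref{eq:explicit}, we get $R^\SM_* = 1 - c_1 + c_1^2 - c_2 + \cdots$ and $R^\SM_{*^2} = -c_1 + 2c_1^2 + c_2 + \cdots$.
The lowest term of $R^\SM_{*^3}$ is $2(c_1^2 + c_2)$ by Example~\ref{ex:triple}.
Therefore
\[ S_\varnothing = -1 + \tfrac{1}{2} c_1 + \tfrac{1}{6} (7c_2 - 2c_1^2) + \cdots, \]
in agreement with the Master Series computed in~\cite{KR25}.
\end{example}

\end{document}
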